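\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{Superpolynomial information ratios and the limits\\ of finite lists of rank inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Shannon inequalities can show that a secret sharing scheme on $n$
parties needs shares about $n$ times as long as the secret, and they can
show no more. We prove that the same ceiling, up to a constant factor,
applies to all linear rank inequalities on any fixed number of variables.
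We then give an infinite list of information inequalities that passes it.
They yield explicit access structures with information ratio at least
$n^{(1/2-o(1))\log\log n}$; the best previous bound was linear. The bound
holds for nonlinear and imperfect schemes and for secrets of every length.
We also obtain bounds of arbitrarily high polynomial degree when the minimal
qualified sets have bounded size, and superpolynomial bounds for matroid
ports, where the Shannon inequalities give only the trivial bound.
\end{abstract}

\section{Introduction}

Linear inequalities among joint entropies (\textit{information
inequalities}) and among dimensions of sums of subspaces (\textit{linear
rank inequalities}) are standard tools for showing that a coding problem
has no efficient solution. Every inequality of the first kind is also of
the second kind~\cite{HRSV}. On four variables the linear rank inequalities
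are generated by those of Shannon and Ingleton~\cite{HRSV}. On five,
Dougherty, Freiling, and Zeger~\cite{DFZ} found the 24 that must be added.
This paper is about how much such lists can prove, and about what lies
beyond them. Our test problem is secret sharing.

All random variables take finitely many values, and logarithms are to
base~2. We write $X_A$ for the tuple $(X_v)_{v\in A}$, and as usual
\begin{align*}
H(A|B) &= H(A,B)-H(B),\\
I(A;B|C) &= H(A|C)-H(A|B,C).
\end{align*}
An \textit{instance} of an inequality is obtained by substituting a set of
variables for each of its variables.

An \textit{access structure} on a finite set $V$ of parties is an
upward-closed family of subsets of $V$, called the \textit{qualified} sets.
We assume that $V$ is qualified and that $\varnothing$ is not. A
\textit{perfect scheme} consists of a secret $S$, with $H(S)>0$, and shares
$X_v$, such that $H(S|X_A)=0$ for qualified $A$ and $I(S;X_A)=0$ for
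unqualified~$A$. The \textit{information ratio} of the access structure is
the infimum of $\max_v H(X_v)/H(S)$ over all perfect schemes.

It is conjectured that some access structures on $n$ parties need
exponentially long shares~\cite{BeimelSurvey}, and the best general
constructions are exponential~\cite{Nir}. The conjecture is known for
linear schemes~\cite{PR}, and Khazaei~\cite{Khazaei} recently extended it
to linear schemes with long secrets. For arbitrary schemes,
Csirmaz~\cite{Csirmaz} proved a lower bound of order $n/\log n$ on the
information ratio, and Williamson~\cite{Williamson} recently improved this
to order~$n$.

Csirmaz also showed that the Shannon inequalities cannot give more than
order~$n$. Beimel and Orlov~\cite{BO} extended this to all information
inequalities on at most five variables. Mart\'in, Padr\'o, and
Yang~\cite{MPY} showed that rank inequalities on a bounded number of
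variables give at most a polynomial bound, with a degree that grows with
the number of variables.

We will use two ways of creating new random variables. The first is
copying~\cite{ZY,DFZcopy}: given $A$ and $B$, one may draw further samples
of $B$, independently, from its conditional distribution given~$A$. The
second is the strong functional representation lemma of Li and El
Gamal~\cite{LE}.

\begin{lemma}\label{lem:sfr}
Let $A,B,C$ be random variables and let $I=I(A;B|C)$. The conditional
distribution of $B$ given $(A,C)$ can be realized as $B=g(A,C,Q)$, where
$Q$ is a finite random variable independent of $(A,C)$ and
\[
H(B|C,Q)\le I+\log(I+1)+4 .
\]
\end{lemma}

\noindent
This is Theorem~1 of~\cite{LE} when $C$ is constant. In general, apply that
case to each value of $C$, with independent auxiliary variables, and use the
concavity of the logarithm.

\section{New lower bounds}

Call a scheme \textit{rough} if $H(S|X_A)\le H(S)/4$ for qualified $A$ and
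$I(S;X_A)\le H(S)/4$ for unqualified $A$. Every perfect scheme is rough.

\begin{theorem}\label{thm:main}
There are explicit access structures on $n$ parties for which every rough
scheme satisfies
\[
\max_v H(X_v)\ \ge\ n^{(1/2-o(1))\log\log n}\,H(S).
\]
In particular, their information ratio is superpolynomial in $n$.
\end{theorem}

\begin{theorem}\label{thm:uniform}
For every $k\ge1$ there is an $m=2^{O(k2^k)}$ with the following property.
For all large $n$ there is an explicit access structure on $n$ parties,
whose minimal qualified sets all have size $m$, for which every rough scheme
satisfies $\max_v H(X_v)=\Omega_k(n^{k/2})\,H(S)$.
\end{theorem}

For minimal qualified sets of fixed size, the previous lower bounds on the
information ratio were sublinear~\cite{BeimelHyper}.

The \textit{port} of a matroid at an element $e$ is the access structure on
the other elements in which a set is qualified when it spans~$e$. For a port
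the Shannon inequalities give no bound above~1, since the rank function of
the matroid satisfies them. Beimel, Livne, and Padr\'o~\cite{BLP} showed
that the true ratio can nevertheless be a constant larger than~1.

\begin{corollary}\label{cor:ports}
There are matroid ports on $n$ parties with information ratio at least
$n^{(1/4-o(1))\log\log n}$.
\end{corollary}

None of this can be obtained from instances of a finite list of inequalities.

\begin{theorem}\label{thm:finite}
Let $p\ge1$. For every access structure on a set $V$ of $n$ parties there is
a real function $h$ on the subsets of $V\cup\{S\}$ such that:

$(a)$ $h(\{S\})=1$, and $h(\{v\})=2^{2^p}n$ for all $v\in V$;

$(b)$ for $A\subseteq V$, the difference $h(A\cup\{S\})-h(A)$ is $0$ if $A$
is qualified and $1$ if it is not; and

$(c)$ $h$ satisfies every instance of every inequality on at most $p$
variables that is a linear rank inequality over some field.
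\end{theorem}

Together with~\cite{Williamson}, this says that for any finite list of
linear rank inequalities containing the Shannon inequalities, the best bound
obtainable by substituting sets of shares and the secret has order
exactly~$n$.

Sections~\ref{sec:systems}--\ref{sec:list} prove Theorems~\ref{thm:main}
and~\ref{thm:uniform}. Section~\ref{sec:finite} proves the other two
statements.

\section{Systems of sets and their inequalities}\label{sec:systems}

Random sets of parties will always be chosen independently of the shares.
An entropy involving a random set means the average over that set.

\begin{definition}
A \textit{system} consists of a finite set $V$ of parties, partitioned into
classes $V_1,\dots,V_m$, and two random subsets $x$ and $y$ of $V$, called
the \textit{row} and the \textit{hole}. The row always contains exactly one
party from each class, and every possible row meets every possible hole.
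The system has \textit{width at most} $w$ if $m\le w$ and always $|y|\le w$.

The system \textit{satisfies $(\eps,\eta)$} if
\begin{equation}\label{eq:sat}
H(T|X_{V\setminus y},P)-H(T|X_x,P)\ \le\ \eps K+\eta\,H(T|P)
\end{equation}
for all random variables $(X_v)_{v\in V}$, $T$, $P$ and all
$K\ge\max_v H(X_v|P)$.
\end{definition}

One may think of $T$ as a secret and of $P$ as public information, but
nothing is assumed about them. The access structure of a system consists of
the sets that contain a possible row. The complement of a hole is
unqualified. So, for a rough scheme with $T=S$ and $P$ constant, the left
side of~\eqref{eq:sat} is at least $H(S)/2$. Hence
\begin{equation}\label{eq:ratio}
\text{if the system satisfies $(\eps,1/4)$, then}\quad
\max_v H(X_v)\ge \frac{H(S)}{4\eps}.
\end{equation}

We need a way for a few parties to name a number. Let $q\ge2$, $r\ge1$, and
$N=q^r$, and put $\Sigma=\{1,\dots,r\}\times\{0,\dots,q-1\}$. If $s\in\Z_N$
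has base-$q$ digits $s_1,\dots,s_r$, let
\[
\sigma(s)=\{(j,s_j):1\le j\le r\},\qquad
\bar\sigma(s)=\Sigma\setminus\sigma(s).
\]
Then $\sigma(s)$ meets $\bar\sigma(s')$ whenever $s\ne s'$.

Our starting system is essentially Csirmaz's example~\cite{Csirmaz}. Its
classes are $\Z_N$ and the $r$ sets $\{j\}\times\{0,\dots,q-1\}$. Its row is
$\{s\}\cup\sigma(s)$ and its hole is $\{s'\}\cup\bar\sigma(s')$, with $s$
and $s'$ uniform in $\Z_N$. It has $N+qr$ parties and width at most $qr$.

\begin{lemma}\label{lem:base}
The starting system satisfies $(qr/N,\,1/N)$.
\end{lemma}

\begin{proof}
Since only averages are involved, we may take $s'=s$. Order $\Z_N$ as
$0,1,\dots,N-1$. For each $s$, the left side of~\eqref{eq:sat} is at most
\begin{align*}
H(T|X_{\sigma(s)},X_{<s},P)-H(T|X_{\sigma(s)},X_{\le s},P)
&= I(T;X_s|X_{\sigma(s)},X_{<s},P)\\
&\le I(T,X_\Sigma;X_s|X_{<s},P).
\end{align*}
By the chain rule, the sum over $s$ is at most
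$H(T,X_\Sigma|P)\le H(T|P)+qrK$.
\end{proof}

Next we define the \textit{square} $\Sys^*$ of a system $\Sys$ with $n$
parties. Each party of $\Sys$ will be replaced by a copy of $\Sys$. Disjoint
copies would need $n^2$ parties, which is too many. Instead, the copies
belonging to one class are laid on top of each other at different shifts,
and each copy has a few parties of its own that name its shift.

Choose $q$ and $r$ with $N=q^r\ge n$, and identify each class $V_c$ with a
subset of $\Z_N$. The parties of $\Sys^*$ are those in the \textit{regions}
\[
R_b=\{b\}\times\{1,\dots,m\}\times\Z_N\qquad(1\le b\le m),
\]
together with a copy $\Sigma_a$ of $\Sigma$ for each $a\in V$. We write
$\sigma_a(s)$ and $\bar\sigma_a(s)$ for the copies of $\sigma(s)$ and
$\bar\sigma(s)$ in $\Sigma_a$. For $A\subseteq V$, put
\[
A[b,s]=\{(b,c,v+s):1\le c\le m,\ v\in A\cap V_c\}\subseteq R_b .
\]

Make the following choices independently:
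\begin{itemize}
\item a row $x=\{a_1,\dots,a_m\}$ of $\Sys$, where $a_b\in V_b$, and further
rows $x_1,\dots,x_m$;
\item a hole $y$ of $\Sys$;
\item for each $a\in V$, a uniform shift $s_a\in\Z_N$ and a hole $y_a$.
\end{itemize}
Put $F_b=x_b[b,s_{a_b}]$, and for $a\in V_b$ put $E_a=y_a[b,s_a]$. The row
and the hole of $\Sys^*$ are distributed as
\begin{equation}\label{eq:star}
x^*=\bigcup_{b=1}^m\bigl(\sigma_{a_b}(s_{a_b})\cup F_b\bigr),\qquad
y^*=\bigcup_{a\in y}\bigl(\bar\sigma_a(s_a)\cup E_a\bigr).
\end{equation}
The classes of $\Sys^*$ are the $m^2$ sets $\{b\}\times\{c\}\times\Z_N$ and,
for each $b$ and $j$, the set of all parties with digit position $j$ in
$\bigcup_{a\in V_b}\Sigma_a$. There are $m(m+r)$ classes, and $x^*$ has one
party in each.

Every possible $x^*$ meets every possible $y^*$, even when the two are built
from different choices. Indeed, $x$ and $y$ share a party $a=a_b$. If the
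two shifts chosen for $a$ differ, the sets meet in $\Sigma_a$. If they
agree, the sets meet in $R_b$, because $x_b$ meets $y_a$. So $\Sys^*$ is a
system.

\begin{theorem}\label{thm:square}
Suppose $\Sys$ has $n$ parties, has width at most $w$, and satisfies
$(\eps,\eta)$. Let $w^*=w(w+qr+1)$. Then $\Sys^*$ has at most $w^*N$ parties
and width at most $w^*$. For every integer $\ell\ge1$ it satisfies
$(\eps^*,\eta^*)$, where
\[
\eps^*=\frac{w^*}{\ell}\,\eps,\qquad
\eta^*=\eps\ell+(w+1)\eta+\frac{(n+2\ell^2)w^2}{N}.
\]
\end{theorem}

\section{Proof of the squaring theorem}

The system $\Sys^*$ has $m^2N+qrn\le w^*N$ parties. The number of classes
and the size of each hole are at most $w(w+qr)$. It remains to prove the
inequality.

We will use~\eqref{eq:sat} for $\Sys$ in two ways. For each $a\in V$ we
construct a substitute share $Z_a$, made of $\ell$ copies of the secret and
of what the rest of a row sees. The inequality for the inner copy of $\Sys$
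shows that $Z_a$, together with the complement of a hole, is nearly as
useful as an inner row. A chain rule shows that $Z_a$ can be made short.
Finally, the inequality for the outer copy of $\Sys$ is applied to the
$Z_a$.

Let $X_v$, $T$, $P$, and $K$ be given for $\Sys^*$. Put $\tau=H(T|P)$ and
$L=\ell^2$. We will use the fact that, for uniform $s$, each party of $R_b$
lies in $x[b,s]$ with probability $1/N$.

\medskip\noindent\textit{Step 1: the public sets.}
In addition to the choices used in~\eqref{eq:star}, make the following
independent \textit{dummy} choices for each $b$:
\begin{itemize}
\item sets $F_{b,1},\dots,F_{b,L}$, each distributed as $x[b,s]$ with $s$ uniform;
\item sets $E_{b,1},\dots,E_{b,L}$, each distributed as $y[b,s]$ with $s$ uniform;
\item integers $t_b$ and $u_b$, uniform in $\{0,\dots,L-1\}$.
\end{itemize}
Let $\omega$ denote the dummy choices together with all the pairs
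$(s_a,y_a)$. Define
\[
\Lambda_b=\bigcup_{t\le t_b}F_{b,t},\qquad
\Theta_b=\bigcup_{a\in V_b}E_a\ \cup\bigcup_{u\le u_b}E_{b,u}.
\]
For $a\in V_b$, let $\Theta_b^a$ be the second union with the term $E_a$
left out. The sets $\Lambda_b$ are made public at the start. The regions are
then made public one at a time, except for the sets~$\Theta_b$. That is, we
put
\[
D_0=\bigcup_{a\in V}\sigma_a(s_a)\cup\bigcup_{b}\Lambda_b,\qquad
D_i=D_{i-1}\cup(R_i\setminus\Theta_i)\quad(1\le i\le m).
\]
For $a\in V_i$, let $G_a=D_{i-1}\cup(R_i\setminus\Theta_i^a)$. This set does
not depend on $y_a$, and
\begin{equation}\label{eq:sandwich}
D_i\subseteq G_a\subseteq D_i\cup E_a .
\end{equation}

\medskip\noindent\textit{Step 2: the substitute shares.}
Fix $\omega$. We define the $Z_a$ class by class. Let $a\in V_i$. If $a$
lies in no possible row, let $Z_a$ be constant. Otherwise, condition the row
$x$ on $a_i=a$, and put
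\[
Y_a=\bigl(x,\ x_{i+1},\dots,x_m,\ Z_{a_1},\dots,Z_{a_{i-1}},\
X_{F_{i+1}},\dots,X_{F_m}\bigr).
\]
Let $Z_a$ consist of $\ell$ pairs $(Y^1,T^1),\dots,(Y^\ell,T^\ell)$. They
are drawn independently, with fresh randomness, from the conditional
distribution of $(Y_a,T)$ given $(X_{G_a},P)$. Thus, given $(X_{G_a},P)$,
these $\ell$ pairs and the original pair $(Y_a,T)$ are independent and
identically distributed.

By induction on $i$, the rule that generates $Z_a$ depends on $\omega$ only
through the shifts, the sets $\Lambda_b$, the sets $\Theta_b$ and
$\Theta_b^{a'}$ with $b<i$, and $\Theta_i^a$. In particular, it does not
depend on $y_a$.

\medskip\noindent\textit{Step 3: the substitutes can replace the rows.}
For $0\le i\le m$, let
\[
h_i=H\bigl(T\,\big|\,P,\ X_{D_i},\ Z_{a_1},\dots,Z_{a_i},\
X_{F_{i+1}},\dots,X_{F_m}\bigr),
\]
averaged over $\omega$ and $x,x_1,\dots,x_m$. Since
$x^*\subseteq D_0\cup F_1\cup\dots\cup F_m$, we have
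$h_0\le H(T|X_{x^*},P)$. We claim that
\begin{equation}\label{eq:hybrid}
h_i\le h_{i-1}+\frac{\eps K}{\ell}+\Bigl(\eta+\frac{(n+L)w}{N}\Bigr)\tau .
\end{equation}

Condition on $a_i=a$, and fix all of $\omega$ except $y_a$. For $v\in V_c$,
let $X'_v$ be the share of the party $(i,c,v+s_a)$ if that party is outside
$\Theta_i^a$, and a constant otherwise. Put
\[
T'=(T^1,\dots,T^\ell),\qquad P'=(P,X_{D_{i-1}},Y^1,\dots,Y^\ell).
\]
The joint distribution of $X'$, $T'$, $P'$ depends on neither $y_a$
nor $x_i$. Also $H(X'_v|P')\le K$ and $H(T'|P')\le\ell\tau$.
So~\eqref{eq:sat} for $\Sys$, with $y_a$ as the hole and $x_i$ as the row,
gives
\begin{equation}\label{eq:inner}
H(T'|X'_{V\setminus y_a},P')-H(T'|X'_{x_i},P')\le\eps K+\eta\ell\tau .
\end{equation}

For each value of $y_a$, the tuple $X'_{V\setminus y_a}$ is a function of
$X_{D_i}$. Therefore
\begin{align*}
H(T'|X'_{V\setminus y_a},P')
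&\ge H(T'|P,X_{D_i},Y^1,\dots,Y^\ell)\\
&\ge\sum_{t=1}^\ell H\bigl(T^t\,\big|\,P,X_{D_i},Y^t,(Y^u,T^u)_{u\ne t}\bigr)\\
&\ge \ell\,H(T|P,X_{D_i},Y_a,Z_a).
\end{align*}
The last line uses $D_i\subseteq G_a$ and the exchangeability of the
$\ell+1$ pairs. Averaged over everything that was fixed, including $a$, it
equals $\ell h_i$.

In the other direction, $X'$ and $X_{D_{i-1}}$ are functions of $X_{G_a}$,
so
\[
H(T'|X'_{x_i},P')\le\sum_{t=1}^\ell H(T^t|X'_{x_i},P,X_{D_{i-1}},Y^t)
=\ell\,H(T|X'_{x_i},P,X_{D_{i-1}},Y_a).
\]
Here $X'_{x_i}=X_{F_i}$ unless $F_i$ meets $\Theta_i^a$, and in that event
the last entropy is still at most~$\tau$. The set $\Theta_i^a$ is
independent of $F_i$ and has at most $(n+L)w$ elements, so the event has
probability at most $(n+L)w/N$. The average of the right side is thus at
most $\ell\bigl(h_{i-1}+(n+L)w\tau/N\bigr)$. Substituting both estimates
in~\eqref{eq:inner} proves~\eqref{eq:hybrid}.

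\medskip\noindent\textit{Step 4: the substitutes carry little information.}
We claim that, for each $a\in V_i$, on average over $\omega$,
\begin{equation}\label{eq:small}
I(Z_a;X_{G_a}|P,X_{D_i})\ \le\ \kappa,\qquad\text{where}\quad
\kappa=\ell\tau+\frac{w(w+qr)K}{\ell}.
\end{equation}
The $\ell$ pairs are conditionally independent given $(X_{G_a},P)$, and
$D_i\subseteq G_a$. So the left side is at most
$\ell\,I(Y_a,T;X_{G_a}|P,X_{D_i})$.

Fix a row $x$ containing $a$, and put
\[
C_b=R_b\setminus\Theta_b^{a_b}\quad(b<i),\qquad C_b=F_b\quad(b>i).
\]
For $b<i$, the variable $Z_{a_b}$ is generated from $P$ and the shares in
$G_{a_b}\subseteq D_i\cup C_b$. Data processing, \eqref{eq:sandwich}, and
the chain rule give
\begin{align}
I(Y_a,T;X_{G_a}|P,X_{D_i})
&\le I\bigl(T,(X_{C_b})_{b\ne i};X_{E_a}\,\big|\,P,X_{D_i}\bigr)\notag\\
&\le\tau+\sum_{b\ne i}
I\bigl(X_{C_b};X_{E_a}\,\big|\,T,P,X_{D_i},(X_{C_c})_{c<b,\,c\ne i}\bigr).
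\label{eq:terms}
\end{align}
There are fewer than $w$ terms in the sum, and $L=\ell^2$. So it is enough
to show that each term has average at most $(w+qr)K/L$.

Consider the term with index $b$. Fix every choice except $s_{a_b}$,
$y_{a_b}$, $x_b$, and the dummy choices for $R_b$. The variables in the
condition fall into three parts:
\begin{itemize}
\item the shares in $D_i\cap R_b$;
\item the shares in $\sigma_{a_b}(s_{a_b})$;
\item a remainder $J$, which includes $P$ and depends on none of the unfixed
choices.
\end{itemize}
Let $U=(X_{E_a},X_{\Sigma_{a_b}})$. This too depends on none of the unfixed
choices, and $H(U|J)\le(w+qr)K$. Moving the second part out of the condition
and enlarging it to all of $\Sigma_{a_b}$, we see that the term is at most
\begin{equation}\label{eq:term}
I\bigl(X_{C_b};U\,\big|\,J,X_{D_i\cap R_b}\bigr).
\end{equation}

Suppose $b>i$. Then $D_i\cap R_b=\Lambda_b$, and $C_b=F_b$ is distributed as
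one more dummy row. Let $\psi(t)$ be the average of
$H(U|J,X_{F_{b,1}\cup\dots\cup F_{b,t}})$. The average of~\eqref{eq:term} is
\[
\frac1L\sum_{t=0}^{L-1}\bigl(\psi(t)-\psi(t+1)\bigr)\le\frac{H(U|J)}{L}.
\]

Suppose $b<i$. Fix $\Lambda_b$ as well, and let $O$ be the fixed set
obtained from $R_b$ by removing all $E_{a'}$ with
$a'\in V_b\setminus\{a_b\}$. Put
$O_u=O\setminus(E_{b,1}\cup\dots\cup E_{b,u})$. Then
\[
C_b=O_{u_b},\qquad D_i\cap R_b=\Lambda_b\cup(O_{u_b}\setminus E_{a_b}),
\]
and $E_{a_b}$ is distributed as one more dummy hole. Let $\psi(u)$ now be
the average of $H(U|J,X_{\Lambda_b},X_{O_u})$. The average
of~\eqref{eq:term} is
\[
\frac1L\sum_{u=0}^{L-1}\bigl(\psi(u+1)-\psi(u)\bigr)\le\frac{H(U|J)}{L}.
\]
This proves~\eqref{eq:small}.

\medskip\noindent\textit{Step 5: the outer inequality.}
Now regard $\omega$ as a random variable. For $a\in V_i$, apply
Lemma~\ref{lem:sfr} with $A=X_{G_a}$, $B=Z_a$, and $C=(\omega,P,X_{D_i})$.
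Choose the auxiliary variables $Q_a$ independently of each other and of
everything else. The joint distribution of the variables constructed so far
is unchanged, but $Z_a$ is now a function of $(X_{G_a},\omega,P,Q_a)$. Let
\[
P''=\bigl(P,\ \omega,\ X_{D_m},\ (Q_a)_{a\in V}\bigr).
\]
By~\eqref{eq:small}, every $a$ has $H(Z_a|P'')\le\kappa'$, where
$\kappa'=\kappa+\log(\kappa+1)+4$. Also $H(T|Z_x,P'')\le h_m$.
So~\eqref{eq:sat} for $\Sys$, applied to the variables $Z_a$, gives
\begin{equation}\label{eq:outer}
H(T|Z_{V\setminus y},P'')\le h_m+\eps\kappa'+\eta\tau .
\end{equation}

Let $B_y=D_m\cup\bigcup_{a\notin y}G_a$. The variables $Z_{V\setminus y}$
and $P''$ are functions of $X_{B_y}$, $P$, $\omega$, and the $Q_a$. Hence
the left side of~\eqref{eq:outer} is at least $H(T|X_{B_y},P)$.

The set $B_y$ misses every $\bar\sigma_a(s_a)$. If $a\in y\cap V_b$, then
$E_a$ is contained in $\Theta_b$ and in $\Theta_b^{a'}$ for every
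$a'\ne a$, so $B_y\cap E_a\subseteq\Lambda_b$. Thus $B_y$ misses $y^*$
unless one of at most $w^2$ parties lies in one of the at most $L$ dummy
rows of its region. That event has probability at most $Lw^2/N$. Therefore
\[
H(T|X_{V^*\setminus y^*},P)\le H(T|X_{B_y},P)+\frac{Lw^2}{N}\,\tau ,
\]
where $V^*$ is the set of parties of $\Sys^*$.

Combine this with~\eqref{eq:outer} and with~\eqref{eq:hybrid} for
$i=1,\dots,m$. Using $m\le w$, we get
\begin{align*}
&H(T|X_{V^*\setminus y^*},P)-H(T|X_{x^*},P)\\
&\qquad\le \eps\kappa'+\eta\tau+\frac{Lw^2}{N}\tau
 +w\Bigl(\frac{\eps K}{\ell}+\eta\tau+\frac{(n+L)w}{N}\tau\Bigr)\\
&\qquad=\eps^*K+\eta^*\tau+\eps\bigl(\log(\kappa+1)+4\bigr).
\end{align*}
To remove the last term, apply this to $M$ independent repetitions of
$(X,T,P)$. The left side, $K$, $\tau$, and $\kappa$ are all multiplied
by~$M$. Divide by $M$ and let $M\to\infty$. This completes the proof of
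Theorem~\ref{thm:square}.\hfill$\blacksquare$

\section{An infinite list of information inequalities}\label{sec:list}

When the width is small, squaring hardly changes the number of parties, and
it divides $\eps$ by nearly the square root of that number. The price is
that the width is squared. We repeat the operation for as long as the width
stays small.

\begin{lemma}\label{lem:iterate}
Let $k,d\ge1$ and $q\ge2$ be integers. Put $R=(2k^2+k)d$ and $\nu=q^{R+d}$,
and suppose that
\begin{equation}\label{eq:cond}
q^d\ge(3qR)^{5\cdot2^k}.
\end{equation}
Then there is an explicit system with at most $\nu$ parties that satisfies
$(\nu^{-k/2},1/4)$. Its number of classes depends only on $k$ and $d$, and
is at most $(2R+2)^{2^k}$.
\end{lemma}

\begin{proof}
For $0\le j\le k$, put
\[
r_j=(2k^2+j)d,\qquad N_j=q^{r_j},\qquad w_j=\tfrac13(3qR)^{2^j}.
\]
Let $\ell=q^{k^2d}$ and $W=3w_k$. Then $N_0=\ell^2$, $r_j\le R$, and
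$\ell\ge q^d\ge W^5$. Let $\Sys_0$ be the starting system with parameters
$q,r_0$, and let $\Sys_{j+1}$ be the square of $\Sys_j$ with parameters
$q,r_{j+1}$.

By induction, $\Sys_j$ has width at most $w_j$ and has $n_j\le w_jN_j$
parties. Indeed, $n_j\le N_{j+1}$, so the square is defined, and
$w_j(w_j+qR+1)\le3w_j^2=w_{j+1}$. In particular $n_k\le\nu$. The numbers of
classes satisfy $m_0=r_0+1$ and $m_{j+1}=m_j(m_j+r_{j+1})$, which gives
$m_j\le\frac12(2R+2)^{2^j}$.

By Lemma~\ref{lem:base} and Theorem~\ref{thm:square}, $\Sys_j$ satisfies
$(\eps_j,\eta_j)$ with
\[
\eps_j\le\frac{w_0w_1\cdots w_j}{\ell^{\,j+2}}\le\frac{W^2}{\ell^{\,j+2}} .
\]
Put $\theta=4W^3/q^d$. Then $\eta_0\le\theta$. Since
$\eps_j\ell\le W^2/\ell\le W^3/q^d$ and
$(n_j+2\ell^2)w_j^2/N_{j+1}\le3W^3/q^d$, we have
$\eta_{j+1}\le(w_j+1)\eta_j+\theta$. Hence
\[
\eta_k\le\theta\prod_{j<k}(w_j+2)\le\theta W\le\frac4W\le\frac14 .
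\]
Finally, $\eps_k\le q^{-(k^3+2k^2-1)d}$, while
$\nu^{k/2}=q^{(k^3+k(k+1)/2)d}$. These give $\eps_k\le\nu^{-k/2}$, because
$2k^2-1\ge k(k+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be large and $\lambda=\log\log n$. Take
\[
q=2,\qquad k=\lfloor\lambda-4\log\lambda\rfloor,\qquad
d=\Bigl\lfloor\frac{\log n}{2k^2+k+1}\Bigr\rfloor .
\]
Then $R\le\log n$. The logarithm of the right side of~\eqref{eq:cond} is at
most $5(\lambda+3)\lambda^{-4}\log n$, whereas $d\ge\lambda^{-2}(\log n)/5$.
So~\eqref{eq:cond} holds. Also $n2^{-(2k^2+k+1)}\le\nu\le n$, so
$\nu=n^{1-o(1)}$. Add parties lying in no minimal qualified set until there
are~$n$. By~\eqref{eq:ratio}, every rough scheme has
$\max_vH(X_v)\ge\nu^{k/2}H(S)/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Fix $k$, and take $d=6\cdot2^k$ and $q=\lfloor n^{1/(R+d)}\rfloor$.
Condition~\eqref{eq:cond} holds once $q\ge(3R)^5$, and
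$n2^{-(R+d)}\le\nu\le n$. The minimal qualified sets are the possible rows.
Their common size is the number of classes, which does not depend on $n$ and
is at most $(2R+2)^{2^k}=2^{O(k2^k)}$. Now apply~\eqref{eq:ratio}.
\end{proof}

\section{Finite lists of rank inequalities; matroid ports}\label{sec:finite}

Both remaining proofs use a variant of the function with which
Csirmaz~\cite{Csirmaz} limited the Shannon inequalities. For $A\subseteq V$,
let $\rho(A)$ be the number of one- or two-element subsets of $V$ that
meet~$A$. Let $\gamma(A)$ be $1$ if $A$ is unqualified and $0$ otherwise.
For a positive integer $M$, define
\begin{equation}\label{eq:h}
h(A)=M\rho(A),\qquad h(A\cup\{S\})=M\rho(A)+\gamma(A).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $M=2^{2^p}$ in~\eqref{eq:h}. Parts $(a)$ and $(b)$ are immediate.

An instance of an inequality on $p$ variables is given by $p$ subsets of
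$V\cup\{S\}$. Group the parties according to which of these subsets contain
them. There are at most $2^p$ nonempty groups, and the instance involves
only unions of groups, with or without~$S$. We will show that $h$, as a
function of the groups and $S$, is the rank function of a family of
subspaces over every sufficiently large field. This is enough. An inequality
that holds over a finite field also holds over its finite extensions, since
restricting scalars multiplies all dimensions by the same number.

For a nonempty set $B$ of groups, let $\mu_B(A)$ be $1$ if $A$ contains a
group in $B$, and $0$ otherwise. This is a rank function. On unions of
groups, $\rho$ is a combination of all the $\mu_B$ with $|B|\le2$, with
positive integer coefficients. If $|B|=z\ge2$ and $A$ contains exactly $u$
groups of $B$, then
\[
\sum_{B'\subseteq B,\ |B'|=2}\mu_{B'}(A)
=\binom z2-\binom{z-u}2=\sum_{j=1}^{z-1}\min(j,u).
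\]
Each term on the right is the rank function of a uniform matroid, and the
term $j=1$ is $\mu_B(A)$. It follows that, for every nonempty $B$, the
function $\rho-\mu_B$ is a sum of rank functions.

Let $B_1,\dots,B_t$ be the complements of the maximal unqualified sets of
groups, so that $1\le t\le M$. Use the scheme of Ito, Saito, and
Nishizeki~\cite{ISN}: take independent vectors $e_1,\dots,e_t$, give $e_j$
to each group in $B_j$, and let $S$ be spanned by $e_1+\dots+e_t$. The rank
function $g$ of these subspaces satisfies
\[
g(A)=\sum_{j}\mu_{B_j}(A),\qquad g(A\cup\{S\})=g(A)+\gamma(A).
\]
Hence
\[
h=g+\sum_{j=1}^t(\rho-\mu_{B_j})+(M-t)\rho ,
\]
where $S$ is the zero subspace in all terms after the first. A sum of rank
functions is the rank function of a direct sum, so $(c)$ follows.
\end{proof}

Replacing $K$ in~\eqref{eq:sat} by $\sum_vH(X_v)$ and taking $P$ constant
gives an unconditional linear information inequality, and hence a linear
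rank inequality. For the systems of Lemma~\ref{lem:iterate}, the function
$h$ above violates this inequality as soon as $2^{2^p}\nu^{2-k/2}<3/4$. So,
for every $p$, our list contains rank inequalities that do not follow from
instances of rank inequalities on $p$ variables.

\begin{proof}[Proof of Corollary~\ref{cor:ports}]
Take an access structure on $n_0=\lfloor\sqrt n\rfloor$ parties from
Theorem~\ref{thm:main}, and define $h$ by~\eqref{eq:h} with $M=1$. For
distinct parties $u,v\notin A$, we have
\[
\rho(A\cup\{v\})-\rho(A)\ge1,\qquad
\rho(A\cup\{u\})+\rho(A\cup\{v\})-\rho(A)-\rho(A\cup\{u,v\})=1 .
\]
The corresponding expressions for $\gamma$ are at least $-1$, and $\gamma$
is nonnegative and nonincreasing. So $h$ is monotone and submodular; that
is, it is an integer polymatroid.

Every integer polymatroid arises from a matroid by grouping its elements:
each $e$ is replaced by a block of $h(\{e\})$ elements, and the rank of a
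union of blocks is the corresponding value of $h$~\cite[Section~11.1]{Oxley}.
Here $S$ becomes a single element and each party becomes a block of $n_0$
elements. Consider the port at $S$, with loops added so that it has $n$
parties. A union of blocks is qualified in the port exactly when the
corresponding set of parties is qualified.

A perfect scheme for the port with ratio $K$ therefore gives a perfect
scheme for the original structure with ratio at most $n_0K$. Hence
$K\ge n_0^{(1/2-o(1))\log\log n_0-1}=n^{(1/4-o(1))\log\log n}$.
\end{proof}

\section{Related work and open questions}

The two questions that close~\cite{DFZ} have been addressed recently.
Sun~\cite{Sun} showed that no finite list generates the linear rank
inequalities on 20 variables. B\'erczi et al.~\cite{Berczi} gave a rank
inequality that does not follow from common informations.
Theorems~\ref{thm:main} and~\ref{thm:finite} show that what a finite list
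misses can amount to a superpolynomial factor.

Several ingredients of the proof come from earlier work.
\begin{itemize}
\item Naming a position in a chain by a few parties is due to
Csirmaz~\cite{Csirmaz}.
\item Copying goes back to Zhang and Yeung~\cite{ZY}. It was used to obtain
infinite families of information inequalities in~\cite{MMRV,Matus}.
\item Revealing a random number of exchangeable samples to reduce
correlation, as in Step~4, is the device of~\cite{Montanari,RT}.
\item Measuring a scheme by the gap on the left side of~\eqref{eq:sat} is
close to the partial secret sharing of Jafari and Khazaei~\cite{JK}.
\end{itemize}
As far as we know, the use of copies as substitute shares and the squaring
recursion are new.

We have not proved the exponential conjecture. The exponent $\log\log n$
arises because each step squares the width, and we do not know how to avoid
this. We end with three questions.

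1) Are there access structures with information ratio $2^{n^{\Omega(1)}}$?
Can such a bound be proved by copying?

2) Is there a version of Theorem~\ref{thm:square} in which the width grows
only by a constant factor? With a comparable gain in $\eps$, this would give
a lower bound of $n^{\Omega(\log n)}$.

3) What is the smallest $m$ for which minimal qualified sets of size $m$ can
force a superlinear information ratio?

\end{document}
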